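\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\vp}{\varphi}
\newcommand{\tP}{\widetilde P}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{The Einstein--Vlasov system with a positive cosmological constant:\\ global existence for large Newtonian data}
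\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider the Einstein--Vlasov system for massive particles, with $\Lambda>0$ and without symmetry. We prove that every smooth, compactly supported Vlasov--Poisson datum, however large, gives rise to a smooth and future causally geodesically complete spacetime once the speed of light is large enough. The density may exceed $\Lambda$ by an arbitrary factor, and the matter need not disperse: the theorem covers static star clusters and their non-symmetric perturbations. We also describe the final state. Finitely many halos of a definite mass survive forever, and all other comoving observers see the spacetime converge to de Sitter space. Since no decay of the matter is available, the estimates are closed uniformly in time with a quarter of a derivative of curvature and no derivative of the distribution function. Smoothness is recovered afterwards.
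\end{abstract}

\textit{MSC2020 Mathematics Subject Classification: 35Q83, 35Q76, 83C05, 83C75, 83F05.}

\section{Introduction}

This paper is about global existence for large, self-gravitating configurations of collisionless matter in a $(3+1)$-dimensional spacetime $(\mathcal M,g)$. The particles have rest mass one and are described by a function $f\geq0$ on the mass shell
\[
\{(x,p)\in T\mathcal M:\ g_x(p,p)=-1,\ p\text{ future-directed}\}.
\]
If $X$ denotes the geodesic spray, the Einstein--Vlasov system is
\begin{equation}\label{EV}
X(f)=0,\qquad \operatorname{Ric}-\tfrac12Rg+\Lambda g=T,\qquad T^{\mu\nu}(x)=\int f\,p^\mu p^\nu ,
\end{equation}
where the integral is taken over the fibre with its induced volume form. We assume $\Lambda>0$ and choose units in which $8\pi G=c=1$ and $\Lambda=3$. The reference solution is de Sitter space,
\[
g_{dS}=-dt^2+e^{2t}|dx|^2 .
\]

\subsection{Historical background}

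In Newtonian gravity collisionless matter never becomes singular. Pfaffelmoser \cite{Pf} and Lions--Perthame \cite{LP} proved global existence for the Vlasov--Poisson system with arbitrary data, and Schaeffer \cite{Sch} simplified the first of these proofs. The corresponding theorem for the relativistic Vlasov--Maxwell system is the subject of the recent preprint \cite{OAI}.

In general relativity no such statement can hold for all data, because a trapped surface forces incompleteness \cite{Pe}. Vlasov matter does form trapped surfaces. This was shown in spherical symmetry by Andr\'easson, Kunze and Rein \cite{AKR}. Without symmetry, and for massless particles, it was shown by Athanasiou, Mondal and Yau \cite{AMY}, following Christodoulou's work in vacuum \cite{C09}. The paper \cite{AMY} is our starting point, and we address the opposite side of the question it treats. Can large Vlasov data without symmetry be shown \emph{not} to collapse? In particular, does the theorem of Pfaffelmoser survive in general relativity for weakly relativistic systems such as galaxies?

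\subsection{The Einstein--Vlasov system}

Rein and Rendall \cite{RR} proved global existence for small spherically symmetric data. Without symmetry, the stability of Minkowski space is due to Taylor \cite{Tay} and Bigorgne, Fajman, Joudioux, Smulevici and Thaller \cite{BFJST} for massless particles, and to Lindblad--Taylor \cite{LT} and Fajman--Joudioux--Smulevici \cite{FJS} for massive ones. Andersson and Fajman \cite{AF} treated the Milne model. For $\Lambda>0$, Ringstr\"om \cite{Ri13} proved the future stability of homogeneous solutions, and Andr\'easson--Ringstr\"om \cite{AR} proved cosmic no-hair in Gowdy symmetry.

In all of these theorems the matter disperses, and the proofs depend on this. They therefore exclude the systems which the Vlasov equation is meant to model. Static solutions do exist, also for $\Lambda>0$ \cite{AFT}. To our knowledge, it was not known for any of them that general small perturbations remain free of singularities.

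For large Newtonian data without symmetry, Rendall \cite{Re} justified the Newtonian limit on a bounded time interval. The closest results that are global in time are those of Liu and Oliynyk \cite{LO1,LO2} on the Einstein--Euler equations with $\Lambda>0$. They require the Newtonian data to be small perturbations of a homogeneous solution.

\subsection{Main Theorem}

An initial data set $(\R^3,\bar g,k,f_0)$ is a smooth solution of the constraint equations, with $f_0=f_0(x,p)$ a function on $T\R^3$. We write $\mathrm e$ for the Euclidean metric, so that $\bar g=k=\mathrm e$ for de Sitter space, and $B_R$ for the ball of radius $R$ about the origin.

\begin{theorem}[Global existence and final state]\label{main}
For every $A\geq1$ there are $\delta_0>0$ and $C$ such that the following holds for $0<\delta\leq\delta_0$. Suppose that an initial data set satisfies, on every unit ball $B\subset\R^3$,
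\begin{enumerate}
\item[(i)] $\|\bar g-\mathrm e\|_{H^{9/4}(B)}+\|k-\mathrm e\|_{H^{5/4}(B)}\leq A\delta^{5/4}$;
\item[(ii)] $0\leq f_0\leq A\delta^{-3}$, and $f_0=0$ for $|p|>A\delta$;
\item[(iii)] $\int_B\int f_0\,dp\,dx\leq A\delta^3$ and $\big\|\int|\nabla_xf_0|\,dp\big\|_{L^2(B)}\leq A\delta^{1/2}$.
\end{enumerate}
\textbf{(a) Global existence.} The future of the data in the maximal globally hyperbolic development is a smooth solution of \eqref{EV} on $[0,\infty)\times\R^3$. It is future causally geodesically complete and contains no closed trapped surface.

\smallskip\noindent
\textbf{(b) Uniform bounds.} For every point $(t_0,x_0)$ there are coordinates $t'=t-t_0$, $x'=\sA(x-x_0)$, with $\sA$ a constant matrix, such that on $\mathcal U=[0,1]\times B_1$ the difference $h^{\mu\nu}=g^{\mu\nu}-g_{dS}^{\mu\nu}$ satisfies
\[
\omega(t_0,x_0):=\|h\|_{L^\infty(\mathcal U)}+\|\partial h\|_{L^2_{t'}L^\infty_{x'}(\mathcal U)}\leq\delta^{9/10}.
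\]
Moreover, on $\mathcal U$ we have $T^{00}\leq C$, and all particles satisfy $|dx'/dt'|\leq C\delta$.

\smallskip\noindent
\textbf{(c) Final state.} There is a set $Z\subset\R^3$ with at most $C$ points in any unit ball, and finite if the total rest mass is finite, with the following properties.
\begin{itemize}
\item If $x_0\in Z$, there is a fixed set of particles of total rest mass at least $\delta^3/C$ which, for every $t_0$, lies in $\{|x'|\leq C\delta\}$ at $t'=0$.
\item If $x_0\notin Z$, then $\omega(t_0,x_0)+\sup_{\mathcal U}T^{00}\to0$ as $t_0\to\infty$.
\end{itemize}
\end{theorem}

The hypotheses are those of the Newtonian limit. The next proposition, proved in Section~\ref{secdata}, shows that they put no restriction on the Newtonian datum and that they include matter which never disperses.

\begin{proposition}\label{data}
\textup{(1)} Let $0\leq F_0\in C_c^\infty(\R^3\times\R^3)$ be arbitrary. There is $A$ such that, for all small $\delta$, there are data satisfying \textup{(i)--(iii)} with
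\[
\bar g=\psi^4\mathrm e,\qquad \psi=1+O(\delta^2),\qquad f_0=\delta^{-3}F_0(x/\delta,\psi^2p/\delta).
\]
\textup{(2)} There is $A$ such that, for all small $\delta$, conditions \textup{(i)--(iii)} hold for the data of a non-vacuum static solution. For these data $Z\neq\emptyset$.
\end{proposition}

\begin{remark}
After a change of units, $\delta^{-1}$ is the speed of light, while $F_0$ and the Hubble constant are fixed. The constant $A$ is arbitrary, so the density can be any multiple of $\Lambda$. The curvature is then not close to that of de Sitter space, and its first derivatives are of size $\delta^{-1}$.
\end{remark}

\begin{remark}
The threshold $\delta_0$ depends on $A$, and we do not treat $\Lambda=0$. Perturbations of the static solutions in Proposition~\ref{data} are future complete by Theorem~\ref{main}. We do not claim that they remain close to the static solution, or that $Z$ remains non-empty.
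\end{remark}

\subsection{Summary of the Novelty of the Results}

\noindent\textbf{Closing the estimates without derivatives of $f$.}
The hierarchy of \cite{AMY} is closed with two derivatives of curvature and three of $f$. In a bound system, neighbouring orbits may separate exponentially, so no derivative of $f$ can be expected to stay bounded. We use only the conserved bounds on $f$ and a bound on its velocity support. Velocity averaging \cite{DL} then gives $1/4$ of a derivative for $T$. Because the particles are slower than light, the metric gains two derivatives over $T$, and not just the single one that the wave equation provides. This is the mechanism of Glassey--Strauss \cite{GS} and Bouchut--Golse--Pallard \cite{BGP}, which we adapt to a rough quasilinear background. The resulting exponent $9/4$ lies just above the threshold $13/6$ of Tataru's Strichartz estimates \cite{Ta}.

\medskip\noindent\textbf{Recovering smoothness.}
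These bounds do not make the force Lipschitz. However, along a slow trajectory the second derivatives of the metric equal a time derivative plus a Coulomb term. The time derivative can be absorbed into the Jacobi field, and the Coulomb term costs only a logarithm. Related integrations along trajectories were used for the Vlasov--Maxwell system in \cite{KS,Pa}.

\medskip\noindent\textbf{Contraction in place of decay.}
The gauge is a simple variant of Ringstr\"om's \cite{Ri08}. A source that lasts forever can make the spatial metric drift. We therefore evolve for a fixed number of Hubble times, zoom in on an observer, and remove the drift by a linear change of coordinates. This operation contracts the gravitational radiation. It also contracts the velocity support, because Schaeffer's bound on the Newtonian impulse is sublinear while Hubble friction is linear. Friction produced by a rescaling is used for a similar purpose, in the repulsive case, in \cite{Wa}.

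\section{Basic setup}

\subsection{Construction of the gauge}

Let $x^0=t$, $\partial=(\partial_t,\nabla)$ and $\Gamma^\mu\!\cdot\Gamma^\nu=g^{\alpha\gamma}g^{\beta\kappa}\Gamma^\mu_{\alpha\beta}\Gamma^\nu_{\gamma\kappa}$. We impose the condition
\[
C^\mu:=\Box_gx^\mu+3\delta^\mu_0=3\delta_0^\mu-g^{\alpha\beta}\Gamma^\mu_{\alpha\beta}=0,
\]
which holds for $g_{dS}$. Regard $C$ as a vector field and let $D$ be the Levi-Civita connection. Bochner's formula for $g^{\mu\nu}=g(dx^\mu,dx^\nu)$ reads
\[
2R^{\mu\nu}=g^{\alpha\beta}\partial_\alpha\partial_\beta g^{\mu\nu}-3\partial_tg^{\mu\nu}-2\,\Gamma^\mu\!\cdot\Gamma^\nu-D^\mu C^\nu-D^\nu C^\mu .
\]
The \emph{reduced system} consists of the Vlasov equation and
\begin{equation}\label{red}
g^{\alpha\beta}\partial_\alpha\partial_\beta g^{\mu\nu}-3\partial_tg^{\mu\nu}
=6g^{\mu\nu}+2\,\Gamma^\mu\!\cdot\Gamma^\nu+2\delta^\mu_0C^\nu+2\delta_0^\nu C^\mu+2T^{\mu\nu}-g^{\mu\nu}\tr T .
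\end{equation}
It is invariant under translations and under constant linear changes of $x$.

We use the standard theory of this system \cite{CB,Ri13}. Smooth data have a smooth local solution, which is unique in domains of dependence. It continues as long as the Sobolev norms stay finite and neither the metric nor the velocity support degenerates. If the constraints hold and $C=0$ initially, then $C\equiv0$ by the Bianchi identity, and \eqref{EV} holds.

\subsection{Coordinates on the mass shell}

We use the coordinate velocity $v^i=p^i/p^0$, and put $v^0=1$ and $|v|_g=(-g_{\alpha\beta}v^\alpha v^\beta)^{1/2}$. The particles obey
\[
\dot x=v,\qquad \dot v^i=a^i:=-\Gamma^i_{\alpha\beta}v^\alpha v^\beta+v^i\,\Gamma^0_{\alpha\beta}v^\alpha v^\beta .
\]
For $g_{dS}$ the acceleration is $a_0=-2v+e^{2t}|v|^2v$. The density of rest mass with respect to $dx\,dv$ is $\vp=f\,|\det g|\,|v|_g^{-5}$, and
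\begin{equation}\label{vlasov}
\partial_t\vp+v\cdot\nabla\vp+\dv_v(a\vp)=0,\qquad T^{\mu\nu}=|\det g|^{-1/2}\int\vp\,\frac{v^\mu v^\nu}{|v|_g}\,dv .
\end{equation}
We write $n=\int\vp\,dv$. The quantities $\sup f$ and $\int n\,dx$ are conserved.

\subsection{The renormalized equations}

The unknown is $u^{\mu\nu}=e^{2t}(g^{\mu\nu}-g^{\mu\nu}_{dS})$. Put $\beta^j=-g^{0j}/g^{00}$, $\gamma^{jk}=-g^{jk}/g^{00}$ and
\[
\cP=\partial_t^2-2\beta^j\partial_j\partial_t-\gamma^{jk}\partial_j\partial_k .
\]
The coefficients are smooth functions of $(t,u)$, with $\beta=0$ and $\gamma=e^{-2t}I$ at $u=0$.

\begin{lemma}\label{structure}
Equation \eqref{red} has the form
\begin{equation}\label{wave}
\cP u+\cB\,\partial u=\cN(t,u,\partial u)+S,\qquad S=\int M(t,u,v)\,\vp\,dv,
\end{equation}
where
\[
(\cB\partial u)^{00}=\partial_tu^{00},\qquad(\cB\partial u)^{0i}=\partial_tu^{0i}-e^{-2t}\partial_iu^{00},\qquad(\cB\partial u)^{ij}=3\partial_tu^{ij}.
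\]
The term $\cN$ is a polynomial of degree two in $\partial u$, with coefficients smooth in $(t,u)$, and it vanishes to second order at $(u,\partial u)=0$. The function $M$ is smooth for small $(u,v)$, and $M^{00}(t,0,0)=-e^{-t}$. Furthermore,
\begin{equation}\label{G00}
\Gamma^i_{00}=e^{-2t}\partial_tu^{0i}+\tfrac12e^{-4t}\partial_iu^{00}+O\big(|u|(|u|+|\partial u|)\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi=g^{00}+1$ and $s^i=g^{0i}$. To first order,
\[
\Gamma^0_{00}=\tfrac12\dot\phi,\quad \Gamma^0_{0i}=\tfrac12\partial_i\phi+e^{2t}s^i,\quad \Gamma^i_{00}=\dot s^i+2s^i+\tfrac12e^{-2t}\partial_i\phi,\quad \Gamma^i_{0j}+\Gamma^j_{0i}=2\delta^{ij}-\dot u^{ij}.
\]
This gives \eqref{G00}. Eliminating the spatial traces $g^{jk}\Gamma^\mu_{jk}$ by the definition of $C^\mu$, we find to first order
\begin{gather*}
\Gamma^0\!\cdot\Gamma^0=3-2C^0+\dot\phi,\qquad \Gamma^0\!\cdot\Gamma^i=-C^i+\dot s^i-\tfrac12e^{-2t}\partial_i\phi,\\
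\Gamma^i\!\cdot\Gamma^j=-2e^{-2t}\big((1-\phi)\delta^{ij}+u^{ij}-\dot u^{ij}\big).
\end{gather*}
The terms $C^\mu$ cancel in \eqref{red}. With $\cP_0=\partial_t^2-e^{-2t}\Delta$, the linearized vacuum equations are therefore
\[
(\cP_0+5\partial_t+6)\phi=0,\qquad(\cP_0+5\partial_t+6)s^i=e^{-2t}\partial_i\phi,\qquad(\cP_0+3\partial_t)u^{ij}=0.
\]
Substituting $(\phi,s^i)=e^{-2t}(u^{00},u^{0i})$ gives $\cB$. Finally, by \eqref{vlasov},
\[
M^{\mu\nu}=\frac{e^{2t}}{g^{00}|\det g|^{1/2}}\Big(\frac{2v^\mu v^\nu}{|v|_g}+g^{\mu\nu}|v|_g\Big).\qedhere
\]
\end{proof}

\subsection{Norms}

Let $P_\lambda$, $\lambda=1,2,4,\dots$, be the inhomogeneous Littlewood--Paley projections in $x$. Their symbols are denoted by $\chi_\lambda$, and $\tP_\lambda$ is a slightly wider projection with $\tP_\lambda P_\lambda=P_\lambda$. We measure velocity averages in $\sH=H^{-3}(\R^3_v)$. Thus $H^\rho\sH$ and $L^q\sH$ are spaces of $\sH$-valued functions of $x$. In a mixed norm the first space refers to time. Note that $L^1_v\subset\sH$. We fix $\alpha=1/20$ and set
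\[
b(t)=\|u(t)\|_{L^\infty}+\|\partial u(t)\|_{C^\alpha}.
\]

Let $A_1\geq A$ be a large absolute multiple of $A$. Let $K\geq A_1$ be the constant of Lemma~\ref{newton} below for $\mathfrak m=2A_1$, and let $K'$ and $L_0$ be the constants of that lemma for $K_0=4K$. Finally, let $L$ be the larger of $L_0$ and an absolute constant fixed in Section~\ref{secend}.

\emph{The letter $C_0$ always denotes an absolute constant. The constants $C$, and those in $\lesssim$, may depend on $A$, and hence on $K$, $K'$ and $L$, but not on $\delta$.} The parameter $\delta$ is chosen last.

\begin{definition}
Smooth, compactly supported data $(u_0,u_1,\vp_0)=(u,\partial_tu,\vp)|_{t=0}$ for the reduced system are \emph{$(\delta,\theta)$-admissible} if
\begin{gather*}
\|u_0\|_{H^{9/4}}+\|u_1\|_{H^{5/4}}\leq\theta\delta^{9/8},\qquad\|\vp_0\|_{H^{1/4}\sH}\leq\theta\delta^{7/6},\qquad|v|\leq\theta K\delta\ \text{ on }\supp\vp_0,\\
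0\leq f\leq A_1\delta^{-3},\qquad\iint\vp_0\,dx\,dv\leq A_1\delta^3 .
\end{gather*}
\end{definition}

The constraints are not required here. Fix cutoffs $0\leq\vartheta_j\leq1$, $j=1,2$, with $\vartheta_j=1$ on $B_{2+j}$ and $\supp\vartheta_j\subset B_{3+j}$. The \emph{truncation} of data $(u_0,u_1,\vp_0)$ is $(\vartheta_2u_0,\vartheta_2u_1,\vartheta_1\vp_0)$. It replaces $f$ by $\vartheta_1f$. Theorem~\ref{main} will follow by iterating the next statement.

\begin{proposition}\label{step}
Let $\delta$ be small depending on $A$. All $(\delta,4)$-admissible data have a smooth solution on $[0,L+2]\times\R^3$, with
\begin{equation}\label{stepbound}
\|u\|_{L^\infty L^\infty}+\|\partial u\|_{L^2L^\infty}\lesssim\delta^{15/16},\qquad e^t|v|\leq K'\delta\ \text{ on }\supp\vp .
\end{equation}
Moreover, there are $t_1\in[L,L+1]$ and a matrix $\sA$ with $\|e^{-t_1}\sA-I\|\leq\frac12$ such that, in the coordinates $t'=t-t_1$, $x'=\sA x$, the truncation of the solution at $t'=0$ is $(\delta,1)$-admissible.
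\end{proposition}

\section{Preliminary estimates}

\subsection{Bootstrap assumptions}

In this section and in Sections~\ref{secenergy} and \ref{secvlasov} we consider a smooth solution on $[0,T]$, $T\leq L+2$, with $(\delta,4)$-admissible data. We assume that
\begin{equation}\label{boot}
\|b\|_{L^2(0,T)}\leq\delta^{15/16},\qquad e^t|v|\leq2K'\delta\ \text{ on }\supp\vp .
\end{equation}
All constants are independent of $T$. Integrating $\partial_tu$ in time and using the conservation laws, we obtain
\begin{equation}\label{basic}
\|u(t)\|_{C^\alpha}\lesssim\delta^{15/16},\qquad\|\vp(t)\|_{L^2_{x,v}}\lesssim1,\qquad\|\vp(t)\|_{L^q\sH}\lesssim\|n(t)\|_{L^q}\lesssim\delta^{3/q}
\end{equation}
for $1\leq q\leq\infty$. Also $|a-a_0|\lesssim b$ on $\supp\vp$.

\subsection{Product and commutator estimates}

In the following lemma, $h$ and $\psi$ may take values in Hilbert spaces with a bounded bilinear pairing, such as $H^3_v$ and $\sH$.

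\begin{lemma}
For $\rho>0$,
\begin{align}
\|h\psi\|_{H^\rho}&\lesssim\|h\|_{L^\infty}\|\psi\|_{H^\rho}+\|h\|_{H^{\rho+1}}\|\psi\|_{L^3},\label{P1}\\
\big\|\lambda^{\rho+1}[P_\lambda,h]\psi\big\|_{\ell^2_\lambda L^2}&\lesssim\|h\|_{W^{1,\infty}}\|\psi\|_{H^\rho}+\|h\|_{H^{\rho+2}}\|\psi\|_{L^3},\label{P2}\\
\big\|\lambda^{\rho}[P_\lambda,h]\nabla\psi\big\|_{\ell^2_\lambda L^2}&\lesssim\|h\|_{W^{1,\infty}}\|\psi\|_{H^\rho}+\|h\|_{H^{\rho+1}}\|\psi\|_{L^\infty}.\label{P3}
\end{align}
\end{lemma}

\begin{proof}
Use the paraproduct decomposition \cite[Ch.~2]{BCD}. When the frequency of $h$ is at most comparable to that of $\psi$, we put $h$ in $L^\infty$. For the commutators we use in addition the bounds
\[
\|[P_\lambda,h]\|_{L^2\to L^2}+\|P_{\geq\lambda}h\|_{L^\infty}\lesssim\lambda^{-1}\|h\|_{W^{1,\infty}}.
\]
The high-high sums converge because $\rho>0$. The remaining interactions are controlled by
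\[
\|P_\lambda h\,P_{\lesssim\lambda}\psi\|_{L^2}\lesssim\|P_\lambda h\|_{L^6}\|\psi\|_{L^3}\lesssim\lambda\|P_\lambda h\|_{L^2}\|\psi\|_{L^3}
\]
in the first two cases, and by $\|P_\lambda h\,\nabla P_{\lesssim\lambda}\psi\|_{L^2}\lesssim\lambda\|P_\lambda h\|_{L^2}\|\psi\|_{L^\infty}$ in the third.
\end{proof}

We also use Moser's estimate $\|F(u)-F(0)\|_{H^r}\lesssim\|u\|_{H^r}$, for smooth $F$ and bounded $u$.

\subsection{Strichartz estimates}

We quote the following theorem of Tataru \cite{Ta}; for the form with the full gradient see \cite[Thm.~3.1]{GT}. Let $\cP$ be uniformly hyperbolic on $J\times\R^3$, with coefficients $G$ satisfying $\|\partial G\|_{L^1L^\infty}+|J|\,\|\partial^2G\|_{L^1L^\infty}\lesssim1$. If $p>2$ and $\frac1p+\frac1q=\frac12$, then
\begin{equation}\label{tataru}
\big\||\nabla|^{-2/p}\partial z\big\|_{L^pL^q}\lesssim\|\partial z\|_{L^\infty L^2}+\|\cP z\|_{L^1L^2}.
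\end{equation}
We need its well-known consequence for rougher coefficients \cite{BC,Ta}.

\begin{lemma}\label{strich}
Assume \eqref{boot}. If $\partial_tz=z'+R$ and $\partial_tz'-2\beta\cdot\nabla z'-\gamma^{jk}\partial_j\partial_kz=R'$, then
\[
\|\tP_\lambda(z',\nabla z)\|_{L^2L^\infty}\lesssim\lambda^{1.19}\big(\|(z',\nabla z)(0)\|_{L^2}+\|(R',\nabla R)\|_{L^1L^2}\big).
\]
\end{lemma}

\begin{proof}
By Duhamel's formula we may assume $\cP z=0$. By the energy estimate we may normalize $\|\partial z\|_{L^\infty L^2}=1$. The case $\lambda\lesssim1$ is Bernstein's inequality. Extend $G=(\beta,\gamma)$ constantly in time and mollify it in spacetime at scale $\lambda^{-2/3}$. This gives $G'$ and $\cP'$ with
\[
\|G-G'\|_{L^1L^\infty}\lesssim\lambda^{-2/3},\qquad\|\partial^2G'\|_{L^1L^\infty}\lesssim\lambda^{2/3}.
\]
Since $\|[\tP_\lambda,G]\nabla\|_{L^2\to L^2}\lesssim\|\nabla G\|_{L^\infty}$, we have $\|\cP'\tP_\lambda z\|_{L^1L^2}\lesssim\lambda^{1/3}$. Split the time interval into $O(\lambda^{1/3})$ intervals $J$, on each of which
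\[
|J|\leq\lambda^{-1/3},\qquad\|\partial^2G'\|_{L^1(J)L^\infty}\leq\lambda^{1/3},\qquad\|\cP'\tP_\lambda z\|_{L^1(J)L^2}\leq1 .
\]
Apply \eqref{tataru} on each $J$, sum, and use Bernstein's inequality. The result is $\|\tP_\lambda\partial z\|_{L^pL^\infty}\lesssim\lambda^{\frac2p+\frac1{3p}+\frac3q}$. The exponent tends to $7/6<1.19$ as $p\to2$.
\end{proof}

\subsection{Velocity averaging}

The next lemma is the averaging lemma of DiPerna and Lions \cite{DL}, with the dependence on the velocity support made explicit.

\begin{lemma}\label{average}
Let $\partial_t\psi+v\cdot\nabla\psi+\dv_vG=0$ on $[0,T]$, where $\psi$ and $G$ are smooth, compactly supported, and supported in $|v|\lesssim\delta$. Then
\[
\|\psi\|_{L^2H^{1/4}\sH}\lesssim\delta^{5/4}\big(\|\psi(0)\|_{L^2_{x,v}}+\|\psi\|_{L^2_{t,x,v}}+\delta^{-1}\|G\|_{L^2_{t,x,v}}\big).
\]
\end{lemma}

\begin{proof}
Extend $\psi$ to $t<0$ by free streaming, multiplied by a cutoff in $t$ that vanishes for $t\leq-1$. Extend $G$ by zero. The equation acquires a right side $h$ with $\|h\|_{L^2}\lesssim\|\psi(0)\|_{L^2}$. Take the Fourier transform in $x$. For $|\xi|\leq\delta^{-1}$ it suffices to use $\|\hat\psi\|_\sH\lesssim\delta^{3/2}\|\hat\psi\|_{L^2_v}$.

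For $|\xi|\geq\delta^{-1}$ put $\nu=(\delta|\xi|)^{1/2}\geq1$. For $t\leq T$, the function $\hat\psi$ agrees with the solution $z$, vanishing in the past, of
\[
(\partial_t+\nu+iv\cdot\xi)z=H-\dv_v\hat G,\qquad H=1_{t\leq T}\,(\nu\hat\psi+\hat h).
\]
Take the Fourier transform in $t$ as well, and denote it by a tilde. Test against $\Psi\in H^3_v\subset C^1_v$, integrating by parts in the term with $G$. We have
\[
\int_{|v|\lesssim\delta}\frac{dv}{\nu^2+(\tau+v\cdot\xi)^2}\lesssim\frac{\delta^2}{\nu|\xi|},\qquad\int_{|v|\lesssim\delta}\frac{|\xi|^2\,dv}{(\nu^2+(\tau+v\cdot\xi)^2)^2}\lesssim\frac{\delta^2|\xi|}{\nu^3}.
\]
Hence, at each $(\tau,\xi)$,
\[
\|\tilde z\|_\sH\lesssim\delta^{5/4}|\xi|^{-1/4}\big(\nu^{-1}\|\tilde H\|_{L^2_v}+\delta^{-1}\|\tilde G\|_{L^2_v}\big).
\]
Plancherel's theorem completes the proof.
\end{proof}

By \eqref{boot} and \eqref{basic} we have $\|a\vp\|_{L^2_{t,x,v}}\lesssim\delta^{15/16}$. Therefore
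\begin{equation}\label{F}
\|\vp\|_{L^2H^{1/4}\sH}\lesssim\delta^{19/16}.
\end{equation}

\section{Construction of initial data}\label{secdata}

\begin{proof}[Proof of Proposition~\ref{data}]
We first note a sufficient condition. Suppose that $\bar g-\mathrm e$ and $k-\mathrm e$ have the form $\delta^2h_\delta(x/\delta)$, with $|\nabla^jh_\delta(y)|\lesssim\langle y\rangle^{-1-j}$ for $j\leq3$. Suppose also that $f_0=\delta^{-3}F_\delta(x/\delta,p/\delta)$, with $F_\delta$ bounded in $C^1$ and supported in a fixed compact set. Then (ii) and (iii) are immediate. On a unit ball the $H^2$ and $H^3$ norms of $\delta^2h_\delta(x/\delta)$ are $O(\delta^{3/2})$ and $O(\delta^{1/2})$, so (i) follows by interpolation.

\smallskip
(1) Put $y=x/\delta$, $\psi=1+\delta^2\chi(y)$ and $k=\bar g+\delta^2\psi^{-2}\varsigma(y)$, with $\varsigma$ symmetric and trace-free. Since $(\tr k)^2/3=\Lambda$, the constraints become
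\[
\dv\varsigma=-\psi^8\int F_0\,w\,dw,\qquad-8\Delta\chi=2\psi^5\int F_0\sqrt{1+\delta^2|w|^2}\,dw+\delta^4\psi^{-7}|\varsigma|^2 ,
\]
where $F_0=F_0(y,w)$ and derivatives are in $y$. Given $\chi$, solve the first equation with the Green function of the conformal Killing Laplacian. This gives $|\varsigma|\lesssim\langle y\rangle^{-2}$. The second equation then defines a map of a large ball of $\{\chi:\langle y\rangle\chi\in L^\infty\}$ into itself, with Lipschitz constant $O(\delta^2)$. By interior elliptic estimates the fixed point is smooth, with $|\nabla^j\chi|\lesssim\langle y\rangle^{-1-j}$ and $|\nabla^j\varsigma|\lesssim\langle y\rangle^{-2-j}$.

\smallskip
(2) We use the standard static ansatz; compare \cite{AFT}. Let
\[
g=-e^{2\mu}d\tau^2+\frac{dr^2}{1-r^2-2m/r}+r^2d\Omega^2,\qquad f=\delta^{-3}F\Big(\frac{E-1}{\delta^2}\Big),
\]
where $E=-g(p,\partial_\tau)$, and $F\geq0$ is smooth and vanishes on $[0,\infty)$. Put $r=\delta s$, $\mu=\delta^2U$ and $m=\delta^3\bar m$. The energy density $\varrho$ and the radial pressure $\delta^2\varpi$ are smooth functions of $(U,\delta)$. The Einstein equations reduce to
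\[
\bar m'=\tfrac12s^2\varrho,\qquad U'=\frac{\bar m/s^2+\frac12\delta^2s\varpi-s}{1-\delta^2s^2-2\delta^2\bar m/s},\qquad\bar m(0)=0,\quad U(0)=-1 .
\]
At $\delta=0$ this is $\Delta U=\frac12\int F(U+\frac12|w|^2)\,dw-3$. For $F=\kappa1_{(-\infty,0)}$, rescaling $s$ by $\kappa^{1/2}$ gives the Lane--Emden equation of index $3/2$, up to a term $3/\kappa$. So for large $\kappa$ the function $U$ has a first zero $s_0$, with $U'(s_0)>0$. This persists for a smooth $F$ close to the step function and for all small $\delta$. Setting $f=0$ for $s\geq s_0$ gives a smooth solution with a Schwarzschild--de Sitter exterior.

Take the spherically symmetric slice whose future unit normal $N$ satisfies $N(r)=r$. The angular eigenvalues of $k$ equal $1$, and the momentum constraint determines the radial one. Explicitly,
\[
\bar g=\frac{dr^2}{1-2m/r}+r^2d\Omega^2,\qquad k=\bar g+\frac{r^2(\varrho+\delta^2\varpi)}{2(1-r^2-2m/r)}\,\frac{dr^2}{1-2m/r}.
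\]
The last term is supported in $r\leq\delta s_0$, and the formulas define data for all $r$. The velocity of the slice relative to the static observers is $O(\delta)$ on the matter. The sufficient condition above therefore holds in Cartesian coordinates with $|x|=r$.

The development contains the whole future of the static centre, where $\tr T$ is a non-zero constant. By uniqueness the gauge is rotation invariant, so the centre is the line $x=0$. Hence $0\in Z$ in Theorem~\ref{main}(c).
\end{proof}

\section{Energy estimates for the metric}\label{secenergy}

\subsection{The Coulomb part}

On a field that moves with velocity $v$ we may replace $\partial_t$ by $-v\cdot\nabla$. The symbol of $\cP$ then becomes
\[
\sigma(t,u,v;\xi)=\gamma^{jk}\xi_j\xi_k-(v\cdot\xi)^2-2(\beta\cdot\xi)(v\cdot\xi).
\]
Fix a cutoff $\zeta(v)$, equal to $1$ near $0$, whose support is so small that $\sigma\gtrsim|\xi|^2$ on it for $t\leq L+2$ and small $u$. For small $\delta$ we have $\zeta=1$ near $\supp\vp$.

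Let $m(t,u,v;\xi)$ be smooth, homogeneous of degree $j$ in $\xi$, and supported in $v\in\supp\zeta$. For $\lambda\geq2$ let $m_\lambda(t,u,v;y)$ be the inverse Fourier transform of $\chi_\lambda m$. With $\bar u=P_{\leq\lambda}u$, define
\[
\Op_\lambda[m]\psi(t,x)=\iint m_\lambda\big(t,\bar u(t,x),v;x-y\big)\,\psi(t,y,v)\,dv\,dy .
\]
The kernel and its derivatives in $(t,u,v)$ are $O(\lambda^{j+3}\langle\lambda y\rangle^{-4})$. Hence
\begin{equation}\label{Op}
\|\Op_\lambda[m]\psi\|_{L^q}\lesssim\lambda^j\|\tP_\lambda\psi\|_{L^q\sH}.
\end{equation}
The chain rule and \eqref{vlasov} give
\begin{equation}\label{rules}
\begin{aligned}
\partial_k\Op_\lambda[m]\psi&=\Op_\lambda[i\xi_km]\psi+\partial_k\bar u\cdot\Op_\lambda[\partial_um]\psi,\\
\partial_t\Op_\lambda[m]\vp&=\Op_\lambda[-i(v\cdot\xi)m]\vp+\Op_\lambda[\nabla_vm](a\vp)+\Op_\lambda[\partial_tm]\vp+\partial_t\bar u\cdot\Op_\lambda[\partial_um]\vp .
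\end{aligned}
\end{equation}
We also record the pointwise bounds
\begin{equation}\label{ubar}
\lambda|u-\bar u|+|\partial\bar u|+\lambda^{-1}|\nabla\partial\bar u|\lesssim b,\qquad|\nabla\bar u|\lesssim\lambda .
\end{equation}

Let $m_0=\zeta M/\sigma$ and $m_1=-i(v\cdot\xi)m_0$. Set $\Phi_1=\Psi_1=0$, and for $\lambda\geq2$ set $\Phi_\lambda=\Op_\lambda[m_0]\vp$ and $\Psi_\lambda=\Op_\lambda[m_1]\vp$. By \eqref{Op}--\eqref{ubar},
\begin{equation}\label{coulomb}
\|(\Psi_\lambda,\nabla\Phi_\lambda)\|_{L^q}\lesssim\lambda^{-1}\|\tP_\lambda\vp\|_{L^q\sH}.
\end{equation}

\subsection{The radiative part}

Define $z_\lambda=P_\lambda u-\Phi_\lambda$, $z'_\lambda=P_\lambda\partial_tu-\Psi_\lambda$ and
\[
e_\lambda(t)^2=e^{2t}\int\big(|z'_\lambda|^2+\gamma^{jk}\partial_jz_\lambda\cdot\partial_kz_\lambda\big)\,dx .
\]
For $r\in\{\frac94,\frac{13}4\}$ put
\begin{gather*}
\cE_r=\big\|\lambda^{r-1}\sup\nolimits_te_\lambda\big\|_{\ell^2_\lambda},\qquad\cX_r=\|u\|_{L^\infty H^{r-1}}+\|\partial u\|_{L^2H^{r-1}},\\
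\mathcal D_r=\|u_0\|_{H^r}+\|u_1\|_{H^{r-1}},\qquad\cF_r=\|\vp_0\|_{H^{r-2}\sH}+\|\vp\|_{L^2H^{r-2}\sH}.
\end{gather*}

\begin{proposition}\label{energy}
Under \eqref{boot}, and for small $\delta$,
\begin{gather*}
\cE_r\leq C_0\mathcal D_r+C\cF_r,\qquad\cX_r\lesssim\mathcal D_r+\cF_r,\\
\|\tP_\lambda(z'_\lambda,\nabla z_\lambda)\|_{L^2L^\infty}\lesssim\lambda^{1.19-(r-1)}(\mathcal D_r+\cF_r).
\end{gather*}
\end{proposition}

\begin{proof}
\emph{The equations.} Define $R_\lambda$ and $R'_\lambda$ by
\[
\partial_tz_\lambda=z'_\lambda+R_\lambda,\qquad\partial_tz'_\lambda-2\beta\cdot\nabla z'_\lambda-\gamma^{jk}\partial_j\partial_kz_\lambda+\cB(z'_\lambda,\nabla z_\lambda)=R'_\lambda .
\]
Let $\lambda\geq2$, and put
\[
\epsilon_\lambda=\lambda^{-1}\big((1+b)\|\tP_\lambda\vp\|_{L^2\sH}+\|\tP_\lambda(a\vp)\|_{L^2\sH}\big),
\]
where the norms are taken at a fixed time. We have $R_\lambda=\Psi_\lambda-\partial_t\Phi_\lambda$, and the principal term cancels by \eqref{rules}. Thus $\|\nabla R_\lambda\|_{L^2}\lesssim\epsilon_\lambda$, by \eqref{Op} and \eqref{ubar}. Next, the choice of $m_0$ and $m_1$ gives the identity
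\[
-i(v\cdot\xi)m_1-2i(\beta\cdot\xi)m_1+\gamma^{jk}\xi_j\xi_km_0=\sigma m_0=\zeta M .
\]
Apply \eqref{rules}, and use \eqref{ubar} to exchange $u$ and $\bar u$ in $\beta$, $\gamma$ and $M$. We obtain
\[
\partial_t\Psi_\lambda-2\beta\cdot\nabla\Psi_\lambda-\gamma^{jk}\partial_j\partial_k\Phi_\lambda+\cB(\Psi_\lambda,\nabla\Phi_\lambda)=\int\zeta M(t,u,v)\,P_\lambda\vp\,dv+O_{L^2}(\epsilon_\lambda).
\]
Subtracting this from $P_\lambda$ applied to \eqref{wave} removes the matter source up to a commutator:
\[
R'_\lambda=[\cP,P_\lambda]u+P_\lambda\cN+\int[P_\lambda,\zeta M]\vp\,dv+O_{L^2}(\epsilon_\lambda).
\]
For $\lambda=1$ we have $R_1=0$ and $R'_1=[\cP,P_1]u+P_1\cN+P_1S$, with $\|P_1S\|_{L^2}\lesssim\|\vp\|_{L^2\sH}$.

\emph{The error terms.} We measure them in $L^1_t\ell^2_\lambda L^2_x$ with the weight $\lambda^{r-1}$.
\begin{itemize}
\item By \eqref{P3} with $\rho=r-1$, the term $[\cP,P_\lambda]u$ is $\lesssim\|b\|_{L^2}\cX_r$.
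\item By the usual product and Moser estimates, $\|\cN\|_{H^{r-1}}\lesssim b\|\partial u\|_{H^{r-1}}+(b+b^2)\|u\|_{H^{r-1}}$. This contributes $\lesssim\|b\|_{L^2}\cX_r$.
\item Apply \eqref{P2} with $\rho=r-2$ and $h=\zeta M(t,u,\cdot)-\zeta M(t,0,\cdot)$. Since $\|\vp\|_{L^3\sH}\lesssim\delta$, the matter commutator is $\lesssim\cF_r+\delta\cX_r$.
\item The function $a-a_0$ is a polynomial in $v$ whose coefficients are components of $\Gamma-\Gamma_{dS}$. These are $O(b)$ in $L^\infty$ and $O(\cX_r)$ in $L^2H^{r-1}$. By \eqref{P1} with $\rho=r-2$, the term $\epsilon_\lambda$ is $\lesssim\cF_r+\delta\cX_r$.
\end{itemize}
Altogether, by Minkowski's inequality,
\begin{equation}\label{errors}
\big\|\lambda^{r-1}\|(R'_\lambda,\nabla R_\lambda)\|_{L^1L^2}\big\|_{\ell^2_\lambda}\lesssim\cF_r+\delta^{15/16}\cX_r .
\end{equation}

\emph{The energy.} We have $\partial_t\gamma=-2\gamma+O(b)$ and $|\nabla\beta|+|\nabla\gamma|\lesssim b$. By Lemma~\ref{structure},
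\[
z'\cdot\cB(z',\nabla z)\geq|z'|^2-C_0e^{-2t}|z'||\nabla z|.
\]
The damping and the decay of $\gamma$ therefore compensate for the weight $e^{2t}$. Integration by parts gives
\[
\frac d{dt}e_\lambda^2\leq(C_0e^{-t}+Cb)\,e_\lambda^2+Ce_\lambda\|(R'_\lambda,\nabla R_\lambda)\|_{L^2}.
\]
For small $\delta$ we have $C\int b\leq1$. Gr\"onwall's inequality, \eqref{errors}, and \eqref{coulomb} at $t=0$ then yield
\[
\cE_r\leq C_0\mathcal D_r+C\cF_r+C\delta^{15/16}\cX_r .
\]
On the other hand, $\cX_r\lesssim\mathcal D_r+\cE_r+\cF_r$, by \eqref{coulomb} and integration in time. Absorbing $\cX_r$ proves the first two estimates. The third follows from Lemma~\ref{strich}, with the $\cB$ term moved to the right side.
\end{proof}

By \eqref{F} and admissibility, $\cF_{9/4}\lesssim\delta^{7/6}$, which is much smaller than $\delta^{9/8}$. Hence
\begin{equation}\label{E94}
\cE_{9/4}\leq C_0\delta^{9/8},\qquad\cX_{9/4}\lesssim\delta^{9/8},\qquad\|\tP_\lambda(z'_\lambda,\nabla z_\lambda)\|_{L^2L^\infty}\lesssim\lambda^{-0.06}\delta^{9/8}.
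\end{equation}

\begin{proposition}\label{improve}
Under \eqref{boot} we have $\|b\|_{L^2}\lesssim\delta^{19/20}$. Moreover, on $\supp\vp$,
\begin{equation}\label{force}
\big|a+2v+\tfrac12e^{-3t}\nabla\Delta^{-1}n\big|\leq\varepsilon_0(t),\qquad\|\varepsilon_0\|_{L^1(0,T)}\lesssim\delta^{9/8}.
\end{equation}
\end{proposition}

\begin{proof}
We have $P_\lambda\partial u=\tP_\lambda(z'_\lambda,\nabla z_\lambda)+\tP_\lambda(\Psi_\lambda,\nabla\Phi_\lambda)$. Since $\alpha<0.06$, the first terms sum to $O(\delta^{9/8})$ in $L^2C^\alpha$. By \eqref{coulomb}, \eqref{basic} and Bernstein's inequality, the second term is bounded in $L^\infty$ by a multiple of
\[
d_\lambda=\lambda^{-1}\min(1,\lambda^3\delta^3).
\]
Now $\sum\lambda^\alpha d_\lambda\lesssim\delta^{1-\alpha}$. This bounds $\partial u$ in $L^2C^\alpha$, and $u$ is bounded by integration in time.

For \eqref{force} we use the pointwise kernel bounds, together with $\vp\geq0$. The symbol $m_1$ contains a factor $v=O(\delta)$, so $|\Psi_\lambda|\lesssim\delta d_\lambda$. The symbol $m_0^{00}$ differs by $O(|\bar u|+|v|)$ from its value $-e^t|\xi|^{-2}$ at $(u,v)=0$. Hence
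\[
|\nabla\Phi^{00}_\lambda-e^tP_\lambda\nabla\Delta^{-1}n|\lesssim(\delta+b)\,d_\lambda\qquad(\lambda\geq2).
\]
Since $\sum d_\lambda\lesssim\delta$ and $|P_1\nabla\Delta^{-1}n|\lesssim\delta^3$, both $\partial_tu$ and $\nabla u^{00}-e^t\nabla\Delta^{-1}n$ are $O(\delta^{9/8})$ in $L^2L^\infty$. Finally, $a^i=-2v^i-\Gamma^i_{00}+O(\delta^3+\delta b)$ on $\supp\vp$, and we conclude by \eqref{G00}.
\end{proof}

\section{Estimates for the Vlasov matter}\label{secvlasov}

\subsection{The support of $f$}

Introduce the Newtonian variables $y=e^tx/\delta$ and $w=e^tv/\delta$. Let $\mu_t$ be the measure $\delta^{-3}\vp\,dx\,dv$, written in these variables. Its mass is at most $A_1$. Its density is $\delta^3e^{-6t}\vp\leq2A_1$. By \eqref{force}, the particles obey
\begin{equation}\label{NH}
\dot y=y+w,\qquad\dot w=-w+E(t,y)+O(\varepsilon(t)),\qquad E=-\frac1{8\pi}\int\frac{y-y'}{|y-y'|^3}\,d\mu_t(y',w'),
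\end{equation}
where $O(\varepsilon)$ denotes a term of size at most $\varepsilon$, and $\int_0^T\varepsilon\lesssim\delta^{1/8}$. This is the Vlasov--Poisson system with a cosmological constant, up to a small error. The following lemma is independent of the rest of the paper.

\begin{lemma}\label{newton}
For every $\mathfrak m\geq1$ there is $K\geq\mathfrak m$, and for every $K_0\geq1$ there are $K'\geq K_0$ and $L_0$, such that the following holds for all $T$. Let $\mu_t$, $0\leq t\leq T$, be smooth compactly supported measures, with mass and density at most $\mathfrak m$. Suppose that they are transported by trajectories satisfying \eqref{NH}, with $\int_0^T\varepsilon\leq1$. If $|w|\leq K_0$ on $\supp\mu_0$, then on $\supp\mu_t$ we have $|w|\leq K'$ for all $t$, and $|w|\leq K/2$ for $t\geq L_0$.
\end{lemma}

\begin{proof}
\emph{Kinetic energy.} Let $\varrho$ be the spatial density, and put
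\[
\cK=\frac12\int|w|^2d\mu_t,\qquad\cV=\frac1{16\pi}\iint\frac{d\mu_t\,d\mu_t}{|y-y'|}.
\]
The bound on the density gives $\|\varrho\|_{5/3}^{5/3}\leq C_{\mathfrak m}\cK$. The Hardy--Littlewood--Sobolev inequality then gives $\cV\leq C_{\mathfrak m}\cK^{1/2}$. From \eqref{NH} we obtain the Layzer--Irvine inequality
\[
(\cK-\cV)'\leq-2\cK+\cV+C_{\mathfrak m}\,\varepsilon\,\cK^{1/2}.
\]
Choose $c_{\mathfrak m}$ so that $H=\cK-\cV+c_{\mathfrak m}\geq1+\cK/2$. Then $H'\leq-H+c_{\mathfrak m}+C_{\mathfrak m}\varepsilon H$, and so
\begin{equation}\label{kin}
\cK(t)\leq C_{\mathfrak m}(1+e^{-t}K_0^2).
\end{equation}

\emph{The impulse.} We follow Schaeffer \cite{Sch}. Let $I$ be an interval of length at most one. In this step, constants depend on $\mathfrak m$ and on an upper bound for $\cK$ on $I$. Let $Q$ be the larger of $64$ and the supremum of $|w|$ over $\supp\mu_t$, $t\in I$. The standard inequality
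\begin{equation}\label{interp}
\big\||y|^{-2}*\varrho\big\|_\infty\lesssim\|\varrho\|_{5/3}^{5/9}\|\varrho\|_\infty^{4/9}
\end{equation}
gives $|E|\lesssim Q^{4/3}$. Put $q=Q^{2/3}$, $\ell=Q^{-13/6}$ and $\tau=cQ^{-2/3}$. If $c$ is small, every velocity changes by at most $q/4$ on an interval $J\subset I$ of length at most $\tau$. Fix a trajectory $(y_*,w_*)$. At each time $t\in J$, split the particles that generate $E(t,y_*)$ into three classes.
\begin{itemize}
\item Those with $|w|\leq q$ or $|w-w_*|\leq q$ have spatial density $\lesssim q^3$. By \eqref{interp} they contribute $\lesssim q^{4/3}$.
\item Those with $|y-y_*|\leq\ell$ contribute $\lesssim\ell Q^3$.
\item Consider a particle which at some time in $J$ belongs to neither class. Throughout $J$ it satisfies $|w|\geq q/2$ and $(w-w_*)\cdot\mathbf n\geq q/2$, for a fixed unit vector $\mathbf n$. Such particles have total mass $\lesssim q^{-2}$. With $s=\min J$, the quantity $e^{s-t}(y-y_*)\cdot\mathbf n$ increases at a rate $\gtrsim q$. Hence $\int_J\max(\ell,|y-y_*|)^{-2}\,dt\lesssim(\ell q)^{-1}$.
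\end{itemize}
It follows that
\[
\int_J|E(t,y_*)|\,dt\lesssim\tau(q^{4/3}+\ell Q^3)+\ell^{-1}q^{-3}\lesssim\tau Q^{8/9}.
\]
Summing over $O(1/\tau)$ intervals gives $\int_I|E(t,y_*)|\,dt\lesssim Q^{8/9}$.

\emph{Friction.} Let $W(t)=\max_{\supp\mu_t}|w|$ and $t_0=\min I$. For $t\in I$ we have shown that
\[
W(t)\leq e^{t_0-t}W(t_0)+CQ^{8/9}+1 .
\]
Since $8/9<1$, this gives first $Q\leq2W(t_0)+C$, and then $W(t_0+1)\leq\frac12W(t_0)+C$. Iteration yields the bound $K'$. For $t_0\geq2\log K_0$ the constant $C$ depends only on $\mathfrak m$, by \eqref{kin}. Further iteration then yields $K$ and $L_0$.
\end{proof}

Proposition~\ref{improve} and Lemma~\ref{newton} improve both assumptions in \eqref{boot}, when $\delta$ is small. By continuity, all the estimates obtained so far hold on the maximal interval of smooth existence within $[0,L+2]$. It remains to show that this interval does not end early. \emph{In the rest of this section, constants may depend on $\delta$ and on all norms of the data, but still not on $T$.}

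\subsection{First derivative control of Vlasov}

Put $\mathfrak l(t)=\log\big(2+\|\nabla_{x,v}\vp(t)\|_{L^\infty}\big)$.

\begin{lemma}\label{along}
Along every trajectory $(x(t),v(t))$ in $\supp\vp$ we can write
\[
(\nabla\partial u)(t,x(t))=\dot Y(t)+H(t),\qquad|Y|\lesssim b,\qquad|H|\lesssim1+b^2+\mathfrak l .
\]
\end{lemma}

\begin{proof}
Fix $t$, and denote by a star the values of the coefficients at $(t,x(t))$. Put $\mathsf d=\partial_t+v(t)\cdot\nabla$ and $\mathsf d'=\partial_t-(v(t)+2\beta_*)\cdot\nabla$. As operators with frozen coefficients,
\[
\cP_*=\mathsf d\,\mathsf d'+\sigma_*(-i\nabla).
\]
For $\lambda\geq2$, let $k_\lambda$ be the kernel of the multiplier $-\chi_\lambda\xi_j\xi_k/\sigma_*$, which has order zero. It has mean zero, and it depends smoothly on the parameters $(t,u_*,v(t))$. At the point $(t,x(t))$,
\[
\partial_j\partial_kP_\lambda u=k_\lambda*\cP_*u-k_\lambda*\mathsf d\,\mathsf d'u .
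\]
Set $Y_\lambda(t)=-(k_\lambda*\mathsf d'u)(t,x(t))$, so that $|Y_\lambda|\lesssim\lambda^{-\alpha}b$. The time derivatives of the parameters are $O(1+b)$. The last term above is therefore $\dot Y_\lambda+O(\lambda^{-\alpha}(b+b^2))$.

In the first term write $\cP_*u=\cP u+(\cP_*-\cP)u$. By \eqref{wave} and \eqref{basic},
\[
|k_\lambda*\cP u|\lesssim\lambda^{-\alpha}(b+b^2)+\|\tP_\lambda S\|_{L^\infty}.
\]
Since $\|S\|_{L^\infty}\lesssim1$ and $\|\nabla S\|_{L^\infty}\lesssim b+\|\nabla\vp\|_{L^\infty}$, we have $\sum_\lambda\|\tP_\lambda S\|_{L^\infty}\lesssim1+b+\mathfrak l$. With $G=(\beta,\gamma)$ and $x=x(t)$, the remaining term is a sum of integrals
\[
\int k_\lambda(x-y)\big(G(y)-G(x)\big)\,\nabla_y\big(\partial u(y)-\partial u(x)\big)\,dy .
\]
After an integration by parts these are bounded by $\lambda^{-\alpha}\|\nabla G\|_{L^\infty}\|\partial u\|_{C^\alpha}\lesssim\lambda^{-\alpha}b^2$.

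Sum over $\lambda$ and note that $|\nabla^2P_1u|\lesssim b$. This proves the claim for $\partial_j\partial_ku$. For the mixed derivatives, use $\partial_k\partial_tu=\mathsf d\,\partial_ku-v^j\partial_j\partial_ku$ and $|\dot v|\lesssim1+b$.
\end{proof}

\begin{proposition}\label{lip}
We have $\|\nabla_{x,v}\vp(t)\|_{L^\infty}\lesssim1+b(t)$.
\end{proposition}

\begin{proof}
The acceleration is affine in $\partial u$. Hence a variation $(J,\dot J)$ of a trajectory satisfies
\[
\ddot J=\mathsf c(t,u,v)\,(\nabla\partial u)\,J+O(b+b^2)J+O(1+b)\dot J,
\]
with $\mathsf c$ smooth. Put $J'=\dot J-\mathsf c\,YJ$. Since $|\dot{\mathsf c}|\lesssim1+b$, Lemma~\ref{along} gives
\[
\Big|\frac d{dt}(J,J')\Big|\lesssim(1+b^2+\mathfrak l)\,|(J,J')| .
\]
Integrate backwards from time $t$, where $|(J,J')|\lesssim(1+b(t))|(J,\dot J)|$. Recall that $f$ is constant along trajectories, and that $\vp$ is $f$ times a smooth function of $(t,u,v)$. As $b\in L^2$, we obtain
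\[
\|\nabla_{x,v}\vp(t)\|_{L^\infty}\lesssim(1+b(t))\exp\Big(C\int_0^t\mathfrak l\Big).
\]
Taking logarithms gives $\mathfrak l(t)\lesssim1+b(t)+\int_0^t\mathfrak l$. By Gr\"onwall's inequality $\int_0^T\mathfrak l\lesssim1$, which proves the claim.
\end{proof}

\subsection{Higher derivative control of Vlasov}

\begin{proposition}\label{smooth}
All Sobolev norms of $(u,\partial_tu,\vp)$ are bounded on $[0,T]$, independently of $T$.
\end{proposition}

\begin{proof}
The function $\nabla\vp$ satisfies the equation of Lemma~\ref{average} with $G=a\nabla\vp+\vp\nabla a$. Its support is bounded, and $\nabla\vp\in L^2L^\infty$ by Proposition~\ref{lip}. By \eqref{E94} and \eqref{coulomb}, we have $a-a_0\in L^\infty L^2$ and $\nabla a\in L^2L^2$ on that support. Hence $\|G\|_{L^2_{t,x,v}}\lesssim1$, and the lemma gives $\cF_{13/4}\lesssim1$.

Now apply Proposition~\ref{energy} with $r=13/4$, and use \eqref{coulomb} and Proposition~\ref{lip}:
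\[
\|\nabla\partial u\|_{L^2L^\infty}\lesssim\sum_\lambda\big(\lambda^{1+1.19-9/4}+\lambda^{-1}\|1+b\|_{L^2}\big)\lesssim1 .
\]
For an integer $j\geq4$ let $N_j=\|u\|_{H^{j+1}}+\|\partial_tu\|_{H^j}+\|\vp\|_{H^j_{x,v}}$. The classical energy and Moser estimates for \eqref{wave} and \eqref{vlasov} bound the growth rate of an equivalent energy by
\[
C\big(1+b^2+\|\nabla\partial u\|_{L^\infty}+\|\vp\|_{W^{1,\infty}_{x,v}}\big)N_j .
\]
The coefficient is integrable in time, so $N_j$ is bounded.
\end{proof}

\section{Completion of the proof of the global existence theorem}\label{secend}

\subsection{Proof of Proposition~\ref{step}}

By Proposition~\ref{smooth}, the solution is smooth on all of $[0,L+2]$, and \eqref{stepbound} holds. By \eqref{F} there is $t_1\in[L,L+1]$ with $\|\vp(t_1)\|_{H^{1/4}\sH}\lesssim\delta^{19/16}$. At this time the Coulomb part is negligible compared with $\delta^{9/8}$, by \eqref{coulomb}. For the lowest frequencies we have
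\[
\|P_1u(t_1)\|_{L^2}\leq\|u_0\|_{L^2}+\int_0^{t_1}e^{-t}e_1(t)\,dt .
\]
Hence \eqref{E94} gives, with an \emph{absolute} constant,
\begin{equation}\label{t1}
\|u(t_1)\|_{H^{9/4}}+e^{t_1}\|\partial_tu(t_1)\|_{H^{5/4}}\leq C_0\delta^{9/8}.
\end{equation}

Let $\underline u=(u^{ij})$ be the spatial block. Put $\mathsf S=(I+\underline u(t_1,0))^{-1/2}$ and $\sA=e^{t_1}\mathsf S$. In the coordinates $t'=t-t_1$, $x'=\sA x$, the new unknowns are
\[
u'^{00}=e^{-2t_1}u^{00},\qquad u'^{0i}=e^{-t_1}\mathsf S^i_ju^{0j},\qquad\underline u'=\mathsf S\big(\underline u-\underline u(t_1,0)\big)\mathsf S .
\]
For $0<\ell\leq1$, scaling and the embeddings $H^{9/4}\subset C^{3/4}$ and $H^{5/4}\subset L^{12}$ give
\[
\|\vartheta_2\,(h(\ell\,\cdot)-h(0))\|_{H^{9/4}}\leq C_0\ell^{3/4}\|h\|_{H^{9/4}},\qquad\|\vartheta_2\,h(\ell\,\cdot)\|_{H^{5/4}}\leq C_0\ell^{-1/4}\|h\|_{H^{5/4}}.
\]
Take $\ell=e^{-t_1}$; the matrix $\mathsf S$, which is close to $I$, changes these bounds by an absolute factor. By \eqref{t1}, the truncated new metric data have norm at most $C_0e^{-3L/4}\delta^{9/8}$. We fix $L\geq10$ so that this is at most $\delta^{9/8}$.

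The truncated new density has $H^{1/4}\sH$ norm $\lesssim\delta^{19/16}$, which is at most $\delta^{7/6}$ for small $\delta$. Since $t_1\geq L_0$, Lemma~\ref{newton} gives $|v'|\leq2e^{t_1}|v|\leq K\delta$. The supremum of $f$ and the rest mass do not increase. The new data are therefore $(\delta,1)$-admissible.\qed

\subsection{Cells}

Consider data as in Theorem~\ref{main}, and choose lapse one and shift zero at $t=0$. The condition $C^\mu=0$ then determines
\[
\partial_tg^{00}=2(\tr k-3),\qquad\partial_tg^{0i}=\bar g^{jl}\bar\Gamma^i_{jl},
\]
while $\partial_tg^{ij}=-2k^{ij}$. By (i), the pair $(u_0,u_1)$ is $O(\delta^{5/4})$ in $H^{9/4}\times H^{5/4}$ on every unit ball. For a test function $\Psi(v)$ we have
\[
\int\vp_0\Psi\,dv=\int f_0\,\Psi\Big(\frac p{\sqrt{1+\bar g(p,p)}}\Big)\det\bar g\,dp .
\]
So by (i)--(iii), $\vp_0$ is locally $O(\delta^{3/2})$ in $L^2\sH$ and $O(\delta^{1/2})$ in $H^1\sH$. By interpolation it is locally $O(\delta^{5/4})$ in $H^{1/4}\sH$. Thus, for small $\delta$, the truncation of the data about any point $x_0$ is $(\delta,4)$-admissible.

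Fix $x_0$ and apply Proposition~\ref{step} repeatedly. This produces a sequence of \emph{cells}, indexed by $j\geq0$. Each cell consists of affine coordinates centred on the line $x=x_0$, a parameter $\delta_{(j)}$, and a solution on $[0,L+2]\times\R^3$ with $(\delta_{(j)},4)$-admissible data. Let $m_j$ be the rest mass of these data. The parameters are defined by $\delta_{(0)}=\delta$ and
\begin{equation}\label{halve}
\delta_{(j+1)}=\begin{cases}\delta_{(j)}/2&\text{if }m_{j+1}\leq A_1(\delta_{(j)}/2)^3,\\ \delta_{(j)}&\text{otherwise.}\end{cases}
\end{equation}
This is legitimate, because $(\delta,1)$-admissible data of mass at most $A_1(\delta/2)^3$ are $(\delta/2,4)$-admissible.

In a cell the coordinate speed of light is at most $1.1\,e^{-t}$. The \emph{core} $[0,L+2]\times B_{3/2}$ therefore depends only on the data in $B_3$, which the truncation does not alter. The data of the next cell are taken from the core. Every point $(t_0,x_0)$ lies in a cell at a local time $\tau_0\in[0,t_1)$, and that cell lasts for at least one more unit of time.

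\subsection{Proof of Theorem~\ref{main}(a) and (b)}

\emph{Patching.} Suppose that a smooth solution of the reduced system with the given data has been constructed on $[0,T]\times\R^3$, where $T\geq0$. By local uniqueness and induction on $j$, it agrees with every cell solution on the part of the core where $t\leq T$. For each $x_0$, the cell containing $(T,x_0)$ extends it to $[T,T+1]\times\{|x-x_0|<\varrho\}$.

For $T$ in a bounded range, only boundedly many matrices $\sA$ have been composed. So $\varrho$ is bounded below, and the speed of light is bounded above, uniformly in $x_0$. Any two of the extensions have the same Cauchy data at $t=T$. By local uniqueness they patch together on $[T,T+\eta]\times\R^3$, where $\eta>0$ depends only on an upper bound for $T$. Repeating this gives a smooth solution on $[0,\infty)\times\R^3$. The slices $t=\mathrm{const}$ are Cauchy surfaces. Hence $C^\mu\equiv0$, and \eqref{EV} holds.

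\emph{Uniform bounds.} Given $(t_0,x_0)$, take the cell that contains it. Shift its time by $\tau_0$ and multiply its spatial coordinates by $e^{\tau_0}$. This is an isometry of $g_{dS}$, and $\mathcal U$ lies in the core. By \eqref{stepbound}, \eqref{vlasov} and $f\leq A\delta^{-3}$, we have on $\mathcal U$
\begin{equation}\label{cellbound}
\omega(t_0,x_0)\lesssim\delta_{(j)}^{15/16},\qquad|dx'/dt'|\lesssim\delta_{(j)},\qquad T^{00}\lesssim\delta^{-3}\delta_{(j)}^3 .
\end{equation}
This proves (b).

\emph{Completeness.} Consider a future inextendible causal geodesic with tangent $p$, where $g(p,p)\in\{0,-1\}$. If it passes through $(t_0,x_0)$, then it stays in $\mathcal U$ for $t'\in[0,1]$. There
\[
\frac d{dt}\log p^0=-\Gamma^0_{\alpha\beta}v^\alpha v^\beta=-e^{2t'}|v|^2+O(|h|+|\partial h|).
\]
Whenever $p^0\geq2$ we have $-g(v,v)\leq\frac14$, and so $e^{2t'}|v|^2\geq\frac12$. The error term integrates to $O(\delta^{9/10})$ over each unit interval. Consequently $p^0$ is bounded. It follows that $t\to\infty$ along the geodesic, and that its affine length $\int dt/p^0$ is infinite.

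Our spacetime embeds into the maximal development. Every point in the future of the data is reached from the data by a timelike geodesic, and by completeness such a geodesic never leaves the image. So the image is the whole future. Finally, the null energy condition holds and the Cauchy surfaces are not compact. Penrose's theorem \cite{Pe} therefore excludes closed trapped surfaces.\qed

\section{The final state}

We prove Theorem~\ref{main}(c). Fix $x_0$. Let $\Pi_j$ be the set of particles which lie in $B_4$ at the initial time of the $j$-th cell, and let $|\Pi_j|$ be their rest mass. During a cell, a particle moves by at most $K'\delta$. So the particles of $\Pi_{j+1}$ start the $j$-th cell in $B_1$, where $\vartheta_1=1$. Hence
\[
\Pi_{j+1}\subset\Pi_j,\qquad m_{j+1}\leq|\Pi_{j+1}|\leq m_j .
\]
Thus $m_j$ decreases to $m_\infty=|\Pi|$, where $\Pi=\bigcap_j\Pi_j$. We define $Z=\{x_0:m_\infty>0\}$.

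If $x_0\notin Z$, the first case of \eqref{halve} occurs infinitely often. Then $\delta_{(j)}\to0$, and \eqref{cellbound} gives the asserted convergence to de Sitter space.

Let $x_0\in Z$. Since $m_j\leq A_1\delta_{(j)}^3$, the parameters $\delta_{(j)}$ eventually equal some $\delta_*>0$. By \eqref{halve},
\begin{equation}\label{lower}
m_\infty\geq A_1(\delta_*/2)^3 .
\end{equation}
Consider a particle of $\Pi$, and let $X_j$ be its position at the start of the $j$-th cell. By \eqref{stepbound}, its position at a local time $\tau_0\in[0,t_1]$ satisfies
\[
|x(\tau_0)|\leq K'\delta_{(j)}e^{-\tau_0}+2e^{-t_1}|X_{j+1}| .
\]
In particular $|X_j|\leq K'\delta_{(j)}+\frac12|X_{j+1}|$. The $X_j$ are bounded and the $\delta_{(j)}$ do not increase, so $|X_j|\leq2K'\delta_{(j)}$. Therefore $|x'|=e^{\tau_0}|x(\tau_0)|\leq5K'\delta$ at all times, as claimed.

The lower bound on the mass comes from the phase space argument of Tremaine and Gunn \cite{TG}. For large $j$, the set $\Pi$ lies in $\{|x|\leq2K'\delta_*,\ |v|\leq4K\delta_*\}$ at the start of the $j$-th cell, and there $\vp\lesssim\delta^{-3}$. Hence $m_\infty\lesssim\delta^{-3}\delta_*^6$. Comparing this with \eqref{lower} gives $\delta_*\gtrsim\delta$, and so $m_\infty\gtrsim\delta^3$.

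Finally, since $\|\sA^{-1}\|\leq\frac12$ at every step, the particles of $\Pi$ converge to $x_0$ in the global coordinates. Different points of $Z$ therefore have disjoint sets $\Pi$. Each such set has mass $\gtrsim\delta^3$ and starts within distance $4$ of its point. By (iii), a unit ball contains at most $C$ points of $Z$, and $Z$ is finite if the total rest mass is finite. This completes the proof of Theorem~\ref{main}.\qed

\begin{thebibliography}{99}\small
\bibitem{AF} L. Andersson, D. Fajman, \textit{Nonlinear stability of the Milne model with matter}, Comm. Math. Phys. 378 (2020).
\bibitem{AFT} H. Andr\'easson, D. Fajman, M. Thaller, \textit{Static solutions to the Einstein--Vlasov system with non-vanishing cosmological constant}, arXiv:1409.5333.
\bibitem{AKR} H. Andr\'easson, M. Kunze, G. Rein, \textit{The formation of black holes in spherically symmetric gravitational collapse}, Math. Ann. 350 (2011).
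\bibitem{AR} H. Andr\'easson, H. Ringstr\"om, \textit{Proof of the cosmic no-hair conjecture in the $\mathbb T^3$-Gowdy symmetric Einstein--Vlasov setting}, arXiv:1306.6223.
\bibitem{AMY} N. Athanasiou, P. Mondal, S.-T. Yau, \textit{The Einstein--Vlasov system in a large data regime}, arXiv preprint (2025).
\bibitem{BC} H. Bahouri, J.-Y. Chemin, \textit{\'Equations d'ondes quasilin\'eaires et estimations de Strichartz}, Amer. J. Math. 121 (1999).
\bibitem{BCD} H. Bahouri, J.-Y. Chemin, R. Danchin, \textit{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer (2011).
\bibitem{BFJST} L. Bigorgne, D. Fajman, J. Joudioux, J. Smulevici, M. Thaller, \textit{Asymptotic stability of Minkowski space-time with non-compactly supported massless Vlasov matter}, Arch. Ration. Mech. Anal. 242 (2021).
\bibitem{BGP} F. Bouchut, F. Golse, C. Pallard, \textit{Nonresonant smoothing for coupled wave + transport equations and the Vlasov--Maxwell system}, Rev. Mat. Iberoamericana 20 (2004).
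\bibitem{CB} Y. Choquet-Bruhat, \textit{Probl\`eme de Cauchy pour le syst\`eme int\'egro-diff\'erentiel d'Einstein--Liouville}, Ann. Inst. Fourier 21 (1971).
\bibitem{C09} D. Christodoulou, \textit{The Formation of Black Holes in General Relativity}, European Mathematical Society (2009).
\bibitem{DL} R. DiPerna, P.-L. Lions, \textit{Global weak solutions of Vlasov--Maxwell systems}, Comm. Pure Appl. Math. 42 (1989).
\bibitem{FJS} D. Fajman, J. Joudioux, J. Smulevici, \textit{The stability of the Minkowski space for the Einstein--Vlasov system}, Anal. PDE 14 (2021).
\bibitem{GT} D.-A. Geba, D. Tataru, \textit{Gradient NLW on curved background in $4+1$ dimensions}, arXiv:0802.3870.
\bibitem{GS} R. Glassey, W. Strauss, \textit{Singularity formation in a collisionless plasma could occur only at high velocities}, Arch. Ration. Mech. Anal. 92 (1986).
\bibitem{KS} S. Klainerman, G. Staffilani, \textit{A new approach to study the Vlasov--Maxwell system}, Commun. Pure Appl. Anal. 1 (2002).
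\bibitem{LT} H. Lindblad, M. Taylor, \textit{Global stability of Minkowski space for the Einstein--Vlasov system in the harmonic gauge}, Arch. Ration. Mech. Anal. 235 (2020).
\bibitem{LP} P.-L. Lions, B. Perthame, \textit{Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system}, Invent. Math. 105 (1991).
\bibitem{LO1} C. Liu, T. Oliynyk, \textit{Newtonian limits of isolated cosmological systems on long time scales}, arXiv:1701.03975.
\bibitem{LO2} C. Liu, T. Oliynyk, \textit{Cosmological Newtonian limits on large spacetime scales}, arXiv:1711.10896.
\bibitem{OAI} OpenAI, \textit{Global classical solutions of the three-dimensional relativistic Vlasov--Maxwell system}, preprint, github.com/openai/math (2026).
\bibitem{Pa} C. Pallard, \textit{On the boundedness of the momentum support of solutions to the relativistic Vlasov--Maxwell system}, Indiana Univ. Math. J. 54 (2005).
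\bibitem{Pe} R. Penrose, \textit{Gravitational collapse and space-time singularities}, Phys. Rev. Lett. 14 (1965).
\bibitem{Pf} K. Pfaffelmoser, \textit{Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data}, J. Differential Equations 95 (1992).
\bibitem{RR} G. Rein, A. Rendall, \textit{Global existence of solutions of the spherically symmetric Vlasov--Einstein system with small initial data}, Comm. Math. Phys. 150 (1992).
\bibitem{Re} A. Rendall, \textit{The Newtonian limit for asymptotically flat solutions of the Vlasov--Einstein system}, Comm. Math. Phys. 163 (1994).
\bibitem{Ri08} H. Ringstr\"om, \textit{Future stability of the Einstein-non-linear scalar field system}, Invent. Math. 173 (2008).
\bibitem{Ri13} H. Ringstr\"om, \textit{On the Topology and Future Stability of the Universe}, Oxford University Press (2013).
\bibitem{Sch} J. Schaeffer, \textit{Global existence of smooth solutions to the Vlasov--Poisson system in three dimensions}, Comm. Partial Differential Equations 16 (1991).
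\bibitem{Ta} D. Tataru, \textit{Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III}, J. Amer. Math. Soc. 15 (2002), 419--442.
\bibitem{Tay} M. Taylor, \textit{The global nonlinear stability of Minkowski space for the massless Einstein--Vlasov system}, Ann. PDE 3 (2017).
\bibitem{TG} S. Tremaine, J. Gunn, \textit{Dynamical role of light neutral leptons in cosmology}, Phys. Rev. Lett. 42 (1979).
\bibitem{Wa} Z. Wang, \textit{Uniform velocity support for the repulsive Vlasov--Poisson system}, arXiv:2611.30914.
\end{thebibliography}
\end{document}
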